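\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Av}{\mathbb{A}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{The Erd\H{o}s discrepancy problem in almost all intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the growth rate in the Erd\H{o}s discrepancy problem, up to the value of an exponent, for almost all intervals of integers. For a typical interval of length $N$, the least discrepancy of a $\pm1$ colouring along homogeneous arithmetic progressions lies between $(\log N)^{c}$ and $O((\log N)^{9/10})$.

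The lower bound fails for at most a proportion $\exp(-N^{1-\e})$ of intervals. Its proof also gives a new proof of Tao's theorem for signs, in which multiplicative functions play no part.

The upper bound is unconditional. It shows that on almost every interval the logarithmic rate proposed by Erd\H{o}s, and attained by modified Dirichlet characters, can be beaten by a power. Neither bound is proved for the initial interval $[1,N]$.
\end{abstract}

\maketitle

\section{Introduction and Results}

Solving a problem of Erd\H{o}s~\cite{Er}, Tao~\cite{TaoEDP} proved that every $f:\mathbb N\to\{-1,+1\}$ satisfies
\begin{equation}\label{eq:edp}
\sup_{d,m\ge1}\Big|\sum_{k\le m}f(dk)\Big|=\infty .
\end{equation}
The main remaining question is how fast these sums must grow. Erd\H{o}s suggested that a sum of size $\gg\log N$ should always occur with $dm\le N$; see~\cite{Go} for the history. This would be sharp. The modified character $f_3$, which is completely multiplicative, equals $1$ at $3$ and agrees at all other primes with the non-principal character $\chi_3$ modulo $3$, has partial sums $O(\log N)$~\cite{BCC}. Tao~\cite[Section 1]{TaoEDP} left open whether any scalar sequence does significantly better.

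The published lower bounds are exponentially smaller, of the shape $(\log\log N)^c$; see McNamara~\cite{Mc} and Helfgott--Radziwi\l\l~\cite[Section 9.4]{HR}. Power-of-logarithm savings are now known for correlations of multiplicative functions~\cite{Pi,OA}. However, the Fourier reduction of Polymath~5, which passes from arbitrary sequences to multiplicative ones, uses differences that are exponentially larger than the lengths of the sums.

Klurman, Mangerel and Ter\"av\"ainen~\cite{KMT} studied the extremality of modified characters over $\mathbb F_q[t]$ by measuring discrepancy inside short intervals far from the origin. In this paper we do this over the integers, for arbitrary sequences of signs. For integers $x\ge0$ and $N\ge1$, put
\[
\mc D(x,N):=\min_{f}\ \max_{d\ge1}\ \max_{J}\Big|\sum_{n\in J,\ d\mid n}f(n)\Big|,
\]
where $f$ runs over the $\pm1$ colourings of $(x,x+N]$ and $J$ over the subintervals of $(x,x+N]$. Up to a factor $2$, Erd\H{o}s's quantity is $\mc D(0,N)$. The function $\mc D(x,N)$ is non-decreasing in $N$ and depends only on $x$ modulo $\lcm(1,\dots,N)$. The colouring $f_3$ gives $\mc D(x,N)\ll\log N$ for every $x$.

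We show that for almost all $x$ the truth is a power of $\log N$ strictly between $0$ and $1$.

\begin{cor}[The discrepancy of a typical interval]\label{cor:main}
Let $c=10^{-5}$. As $N\to\infty$, for all $x$ outside a set of density $o(1)$ we have
\[
(\log N)^{c}\le\mc D(x,N)\ll(\log N)^{9/10}.
\]
\end{cor}

This follows from Theorems~\ref{thm:lower} and~\ref{thm:upper} below. Neither exponent has been optimized.

\subsection{The lower bound}
The lower bound needs little randomness. One may start from \emph{any} interval, such as $[1,N]$, and randomize only the positions of the multiples of some very large primes.

\begin{thm}[A power of the logarithm is necessary]\label{thm:lower}
Let $c=10^{-5}$, let $0<\e\le1/10$, and let $N$ be large in terms of $\e$. Let $\mc P$ be the set of primes in $(N^{1-2\e},N^{1-\e}]$, and let $x_0$ be any integer. Choose $x$ modulo $\lcm(1,\dots,N)$ uniformly at random, subject to $x\equiv x_0\pmod d$ for all $d\le N$ with no prime factor in $\mc P$. Then
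\[
\PP\big(\mc D(x,N)\le(\log N)^c\big)\le\exp(-N^{1-3\e}).
\]
\end{thm}

Averaging over $x_0$ gives the following strengthening of~\eqref{eq:edp}.

\begin{cor}
Let $\e>0$ and let $N$ be large in terms of $\e$. There is a set of $x$ of density at least $1-\exp(-N^{1-\e})$ such that, for every $f:\mathbb N\to\{-1,+1\}$, the interval $(x,x+N]$ contains a run of consecutive multiples of some $d\le N$ on which $f$ has sum exceeding $(\log N)^c$ in absolute value.
\end{cor}

The proof does not use the Fourier reduction, the Matom\"aki--Radziwi\l\l{} theorem, or any case of Elliott's conjecture. Its arithmetic inputs are classical estimates for primes.

\subsection{The upper bound}
In the other direction, modified characters are far from extremal on a typical interval.

\begin{thm}[The full logarithm is not necessary]\label{thm:upper}
For all large $N$, we have $\mc D(x,N)\ll(\log N)^{9/10}$ for all $x$ outside a set of density at most $\exp(-\exp((\log N)^{3/4}))$.
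\end{thm}

\subsection{The initial interval}
These results fall short of settling Erd\H{o}s's question about $\mc D(0,N)$ in either direction. A single residue class modulo $\lcm(1,\dots,N)$ has density $\exp(-(1+o(1))N)$, so $x=0$ may lie in both exceptional sets. The lower bound needs many independent random residues. The upper bound needs integers of the interval that have no prime factor up to $N$.

\section{Strategy of Proofs}

\subsection{The lower bound}
Suppose that many choices of the residues $a_p=-x\bmod p$, $p\in\mc P$, admit a colouring of discrepancy at most $W=(\log N)^c$. Choosing these residues at random produces a random colouring $f$. Our aim is to show that $f$ then has small sums along nearly all progressions with difference $Dp$ and length up to $\exp(W^{O(1)})$, \emph{whatever their residue modulo $p$}. Here $D$ is a suitable random dilation. Fourier analysis shows that this is impossible. That last step is modelled on the generalized Borwein--Choi--Coons argument of Polymath~5 and Tao~\cite[Section 4]{TaoEDP}.

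The difficulty is that $f$ might differ from a structured sequence on an irregular set of exponentially small density $\eta$. Error terms of size $W^{-O(1)}$ cannot detect such a set. We therefore measure $\eta$ by a conditional entropy and prove three estimates, each \emph{proportional to $\eta$}.
\begin{enumerate}
\item Entropy $\eta$ forces many progressions of difference $Dp$ to have large sums (Lemma~\ref{lem:many}).
\item Such progressions cannot lie in the class $a_p$, so they reveal information about $a_p$. Their number is thus bounded by the joint entropy of $f$ on intervals (Lemma~\ref{lem:decrement}).
\item This joint entropy is much less than $\eta$ per integer, because a typical integer lies on many progressions with small sums (Lemma~\ref{lem:compress}).
\end{enumerate}
Together these halve $\eta$ over a short range of scales, and iteration makes it exponentially small.

Step (2) is a form of Tao's entropy decrement argument~\cite{TaoChowla}; see also~\cite{FH}. Step (3) uses the pinning lemma of Montanari~\cite{Mo} and Raghavendra--Tan~\cite{RT} on a graph of large degree, as in Brand\~ao--Harrow~\cite{BH}.

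\subsection{The upper bound}
We start from $f_3$ and change a sparse set of signs. In a typical interval, every long run of multiples of $s$ contains integers whose only divisors up to $N$ are the divisors of $s$. This is a property of the random sieve studied by Banks, Ford and Tao~\cite{BFT}. It lets us repair the progressions in decreasing order of their differences. A repair for $s$ disturbs every divisor of $s$. We cancel the average effect of the disturbances exactly by M\"obius inversion, and control the rounding errors by the Lov\'asz local lemma.

\subsection{Structure of the Paper}
Section~\ref{sec:notation} lists notation and standard tools. Sections~\ref{sec:lower} and~\ref{sec:upper} prove Theorems~\ref{thm:lower} and~\ref{thm:upper}. They are independent, and each has its own parameters.

\section{Notation}\label{sec:notation}

We write $[N]=\{1,\dots,N\}$ and $e(\theta)=e^{2\pi i\theta}$. The distance from $\theta$ to $\mathbb Z$ is $\|\theta\|$, and $\omega(d)$ is the number of distinct prime factors of $d$. We translate $(x,x+N]$ to $[N]$ and put
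\[
L_d:=\{n\in[N]:\ d\mid x+n\}.
\]
Given $W$, a finite sequence of signs is \emph{balanced} if all sums of consecutive terms have absolute value at most $W$. So $\mc D(x,N)\le W$ means that some $f:[N]\to\{-1,+1\}$ is balanced on every $L_d$.

The symbols $\HH$ and $\II$ denote entropy and mutual information, with natural logarithms. If $\pi$ is the joint law of $(X,Y)$ and $\pi'$ is the product of its marginals, then
\begin{equation}\label{eq:pinsker}
\II(X;Y)\ge\sum\big(\sqrt{\pi}-\sqrt{\pi'}\big)^2,\qquad \II(X;Y)\ge\tfrac12\Big(\sum|\pi-\pi'|\Big)^2 .
\end{equation}
We use the inequalities of Chernoff, Bernstein and McDiarmid~\cite{BLM}. We also use the local lemma~\cite[Chapter 5]{AS}: finitely many events of probability at most $\rho$, each mutually independent of all but $\Delta$ of the others, can all be avoided if $e\rho(\Delta+1)\le1$.

Finally, let $P$ be large and let $\E_p$ be the average over primes in $(P,2P]$.
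\begin{itemize}
\item[(P1)] If $|\E_pe(p\theta)|\ge\delta\ge(\log P)^{-1/2}$, then $\theta=a/q+O(1/(\delta P))$ with $q\ll\delta^{-2}$. This follows from Vinogradov's bound on the minor arcs and the Siegel--Walfisz theorem on the major arcs~\cite[Chapters 25--26]{Da}.
\item[(P2)] If $m\le\exp((\log P)^{2/5})$ and $\operatorname{rad}(m)\le(\log P)^{1/2}$, then each reduced class modulo $m$ contains a proportion $\gg1/m$ of these primes. This is the prime number theorem for progressions~\cite[Chapter 20]{Da}. An exceptional zero is harmless by~\cite[Chapter 14]{Da}, since a real character modulo $m$ has conductor at most $4\operatorname{rad}(m)$.
\end{itemize}

\section{The Lower Bound}\label{sec:lower}

\subsection{Reduction to generic progressions}
Implied constants in this section may depend on $\e$. Put
\[
W=(\log N)^c,\qquad Q=\lceil W^{25}\rceil,\qquad\Lambda=Q^6,\qquad H=2^{10\Lambda},\qquad R=H^{\Lambda^{200}}.
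\]
Let $\mc Q$ be the set of primes in $(H,R]$. By Mertens' theorem,
\[
\lambda:=\sum_{q\in\mc Q}\frac1q=200\log\Lambda+o(1).
\]
We use a random dilation $D=D_1D_2$ with independent factors.
\begin{itemize}
\item $D_1=\prod_{r\le Q}r^{u_r}$, where $r$ runs over primes and the $u_r$ are independent and uniform in $\{0,\dots,Q^7-1\}$.
\item $D_2$ is the product of a random subset of $\mc Q$. Each $q$ is included independently with probability $\Lambda/(q+\Lambda)$, and we then condition on $\omega(D_2)\le2\Lambda\lambda$. On its support, $\PP(D_2=d)$ is proportional to $\Lambda^{\omega(d)}/d$.
\end{itemize}
Let $B$ be the least power of $2$ exceeding $\exp(\sqrt{\log N})$. The logarithms of $D$, $H$ and $R^\lambda$ are $O(\Lambda^{203})$, so
\begin{equation}\label{eq:sizes}
D,\ H,\ R^{\lambda},\ \log N\le\exp((\log N)^{1/3})=B^{o(1)},\qquad B=N^{o(1)}.
\end{equation}

Suppose that Theorem~\ref{thm:lower} fails. The choices of $x$ correspond to vectors $\ba=(a_p)_{p\in\mc P}$, where $a_p=-x\bmod p$. More than a proportion $\exp(-N^{1-3\e})$ of these vectors admit a colouring that is balanced on every $L_d$. Fix such a colouring for each of them. From now on $\ba$ is uniform on this set of vectors and independent of $D$, and $f$ is the corresponding random colouring, extended by $0$ outside $[N]$.

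If $d\le N$ has no prime factor in $\mc P$, then $L_d=\{n\in[N]:d\mid x_0+n\}$ does not depend on $\ba$. For $p\in\mc P$ we have $L_{Dp}=\{n\in L_D:n\equiv a_p\pmod p\}$.

\begin{prop}\label{prop:generic}
There is $P\in[N^{1/2},N]$ such that, for every $K\le2^\Lambda$,
\[
\E_{\ba}\,\E_D\,\E_{P<p\le2P}\ \frac DN\sum_{m\in\mathbb Z}\Big|\sum_{0\le i<K}f\big(D(m+ip)-x_0\big)\Big|^2\le2W^2 .
\]
\end{prop}

\begin{proof}[Deduction of Theorem~\ref{thm:lower} assuming Proposition~\ref{prop:generic}]
For $d\le B$ define
\[
F_d(\alpha)=\sum_{m\in\mathbb Z}f(dm-x_0)e(m\alpha),\qquad \sigma_d(E)=\frac dN\int_E\E_{\ba}|F_d(\alpha)|^2\,d\alpha ,
\]
and let $\sigma=\E_D\sigma_D$. These measures on $\mathbb R/\mathbb Z$ have mass $1+o(1)$. Put
\[
\Psi(\theta)=\min(2^\Lambda,\|\theta\|^{-1})^2,\qquad w(\alpha)=\Psi(\alpha)+\E_p\Psi(p\alpha).
\]
The average of $|\sum_{i<K}e(i\theta)|^2$ over $K\le2^\Lambda$ is $\gg\Psi(\theta)$. The bound of the proposition also holds with $1$ in place of $p$, since $f$ is balanced on $L_D$. Parseval's identity therefore gives
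\begin{equation}\label{eq:w}
\int w\,d\sigma\ll W^2 .
\end{equation}

\textbf{Step 1: Locating the mass.}
For a prime $r$, let $\mathfrak M_r$ be the set of $\alpha$ within $Q/P$ of a reduced fraction $a/q$ with $q\le Q$ and $r\mid q$. Suppose that $w(\alpha)\le W^3$, and put $y=W^4$. Then $\|p\alpha\|\le1/y$ holds for less than a proportion $1/y$ of the primes, whereas equidistribution would give $2/y$. By the Erd\H{o}s--Tur\'an inequality, $|\E_pe(kp\alpha)|\ge y^{-2}$ for some $1\le k\le y^2$. By (P1), $\alpha$ is within $O(y^2/P)$ of a fraction with denominator $O(y^6)$. This fraction is not an integer, since $\Psi(\alpha)\le W^3$. Hence $\alpha\in\mathfrak M_r$ for some $r\le Q$. By~\eqref{eq:w} and Markov's inequality, we can now fix a prime $r\le Q$ with $\sigma(\mathfrak M_r)\ge1/(2Q)$.

\textbf{Step 2: Dilating.}
Let $1\le i\le Q^5$, so that $r^i\le2^\Lambda$. The laws of $D$ and $Dr^i$ differ by at most $Q^{-2}$ in total variation, so $\E_D\sigma_{Dr^i}(\mathfrak M_r)\ge1/(4Q)$. Also, $F_{Dr^i}(\alpha)$ is the average of $F_D$ over the $r^i$ preimages of $\alpha$ under multiplication by $r^i$. By Cauchy--Schwarz,
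\[
\sigma_{Dr^i}(\mathfrak M_r)\le r^i\,\sigma_D(\{\alpha:r^i\alpha\in\mathfrak M_r\}).
\]
Summing over $i$, we obtain
\begin{equation}\label{eq:dilate}
\int\sum_{1\le i\le Q^5}r^i\,1_{r^i\alpha\in\mathfrak M_r}\,d\sigma(\alpha)\ge Q^4/4 .
\end{equation}

\textbf{Step 3: The contradiction.}
If $r^i\alpha\in\mathfrak M_r$, then $\alpha$ is within $Q/(Pr^i)$ of a fraction $b/(qr^i)$ with $(b,q)=1$, $q\le Q$ and $r\mid q$. This fraction is reduced. By (P2), a proportion $\gg1/(Qr^i)$ of the primes satisfy $pb\equiv1\pmod{qr^i}$, and for them $\|p\alpha\|\le3Q/r^i$. Thus $w(\alpha)\gg r^i/Q^3$. The integrand in~\eqref{eq:dilate} is at most twice its largest term, so it is $O(Q^3w(\alpha))$. Then~\eqref{eq:w} gives $Q\ll W^2$, which is false.
\end{proof}

The rest of the section proves Proposition~\ref{prop:generic}.

\subsection{Two lemmas on random signs}
A random sign $X$ of variance $v$ has entropy $O(v\log(2/v))$, so
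\begin{equation}\label{eq:entvar}
\HH(X)\ll\Lambda\,(\Var X+1/H).
\end{equation}
It is important that the next bound does not depend on the number of variables.

\begin{lem}\label{lem:balanced}
If the random signs $X_1,\dots,X_K$ always form a balanced sequence, then
\[
\sum_i\Var X_i\ll W^2\Big(1+\sum_{i\ne i'}\II(X_i;X_{i'})\Big).
\]
\end{lem}

\begin{proof}
Write $v_i=\Var X_i$ and $\iota_{ii'}=\II(X_i;X_{i'})$. Let $E_i$ be the event that $X_i$ takes its less likely value, so that $u_i:=\PP(E_i)\le v_i/2$. By~\eqref{eq:pinsker}, the square roots of $\PP(E_i\cap E_{i'})$ and $u_iu_{i'}$ differ by at most $\sqrt{\iota_{ii'}}$. Hence
\[
|\Cov(X_i,X_{i'})|=4\,|\PP(E_i\cap E_{i'})-u_iu_{i'}|\le4\sqrt{\iota_{ii'}v_iv_{i'}}+4\iota_{ii'}.
\]
Cut the indices greedily into segments on which $V:=\sum v_i$ lies in $[2W^2,2W^2+1]$, leaving a remainder with $V<2W^2$. The sum of the $X_i$ over a segment has variance at most $W^2\le V/2$. Let $\Sigma$ be the sum of $\iota_{ii'}$ over distinct $i,i'$ in the segment. By Cauchy--Schwarz,
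\[
V/2\le\sum_{i\ne i'}|\Cov(X_i,X_{i'})|\le4V\sqrt\Sigma+4\Sigma .
\]
So $\Sigma\ge1/100$ for every segment, which proves the lemma.
\end{proof}

\begin{lem}\label{lem:unbalanced}
Let $X_1,\dots,X_K$ be random signs, with $K\le H$. Let $\gamma$ be the sum of $\II(X_i;(X_t)_{t\in T})$ over all $i$ and all sets $T\not\ni i$ with $1\le|T|\le3$. Let $U$ be the largest number of disjoint unbalanced segments of the sequence. Then
\[
\sum_i\Var X_i\ll W^2(1+\E U)+H^{11}\gamma .
\]
\end{lem}

\begin{proof}
We may assume that $\gamma\le H^{-10}$. Cut the indices as before, now with $V\in[10W^2,10W^2+1]$, and let $S$ be the sum over one segment. By~\eqref{eq:pinsker}, any four of the variables are independent up to $O(H^{-5})$ in total variation. Hence $\Var S=V+O(1/H)$ and $\E(S-\E S)^4\ll W^4$. For an independent copy $S'$ we get $\E(S-S')^2\ge16W^2$ and $\E(S-S')^4\ll W^4$. The Paley--Zygmund inequality gives $\PP(|S-S'|>2W)\gg1$, and so $\PP(|S|>W)\gg1$. Now sum over the segments.
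\end{proof}

\subsection{Integers lying on many progressions}
For a function $\phi(D,n)$, write
\[
\Av\phi:=\E_D\,\frac DN\sum_{n\in L_D}\phi(D,n).
\]
Thus $\Av1=1+o(1)$. Put $k_0=\lfloor\lambda/8\rfloor$, so that $2^{k_0}\ge\Lambda^{16}$. Given $D$, call $n\in L_D$ \emph{rich} if $n\in L_{Dq}$ for at least $k_0$ primes $q\in\mc Q$, and \emph{poor} otherwise. The purpose of $D_2$ is to stop a function of $n$ alone from concentrating on poor points.

\begin{lem}\label{lem:poor}
For every $\phi:[N]\to[0,1]$ we have $\Av(\phi(n)1_{n\text{ poor}})\ll\Lambda^{-8}\Av\phi+1/H$.
\end{lem}

\begin{proof}
Fix $D_1$ and $n\in L_{D_1}$, and let $\mc Q_n=\{q\in\mc Q:n\in L_q\}$. The weight that $\Av$ gives to $(D_1D_2,n)$ is proportional to $\Lambda^{\omega(D_2)}$, where $D_2$ runs over products of at most $2\Lambda\lambda$ distinct primes of $\mc Q_n$. Under these weights, the number of $q\in\mc Q_n$ not dividing $D_2$ is binomial with parameters $|\mc Q_n|$ and $1/(\Lambda+1)$, conditioned to be at least $|\mc Q_n|-2\Lambda\lambda$. The conditioning only increases it, and each such $q$ has $n\in L_{Dq}$.

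If $|\mc Q_n|\ge(\Lambda+1)\lambda/2$, Chernoff's inequality shows that $n$ is poor for at most a proportion $e^{-\lambda/8}\le\Lambda^{-8}$ of the weight. The other $n$ occur only when $\omega(D_2)<(\Lambda+1)\lambda/2$. Before conditioning, $\omega(D_2)$ has mean $(1+o(1))\Lambda\lambda$, so this event has probability $O(e^{-\Lambda\lambda/10})=O(1/H)$.
\end{proof}

\subsection{The entropy argument}
Let $\mc J$ be the set of integers $j$ with $(2^j,2^{j+1}]\subset(N^{1-2\e},N^{1-\e}]$, so that $|\mc J|\asymp\log N$. Let $\mc P_j$ be the set of primes in $(2^j,2^{j+1}]$. Put $\ba_j=(a_p)_{p\in\mc P_j}$ and $\ba_{<j}=(\ba_i)_{i\in\mc J,\,i<j}$. A \emph{$j$-block} is a non-empty set of the form $[N]\cap(k2^jB,(k+1)2^jB]$.

We shall choose an increasing sequence of sets $Z_j\subset[N]$, depending on neither $\ba$ nor $D$. For a point or interval $I$ contained in a $j$-block $I^*$, we then define
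\[
\mc F_j(I):=\big(\ba_{<j},\ f|_{Z_j\cap I^*}\big).
\]
All entropies below are computed with $D$ and $p$ fixed.

\begin{lem}\label{lem:sample}
The sets $Z_j$ can be chosen so that, for each $j\in\mc J$, we have $|Z_j|\le N/B^3$ and
\[
\Gamma_j:=\Av\ \E_{p\in\mc P_j}\sum_T\II\big(f(n);f|_{n+DpT}\ \big|\ \mc F_j(n)\big)\le B^{-1/2}.
\]
Here $T$ runs over the sets of one, two or three non-zero integers in $[-H,H]$ for which $n+DpT$ lies in the $j$-block of $n$.
\end{lem}

\begin{proof}
Suppose that $Z_{j-1}$ has been chosen, starting from the empty set. Let $Y_1,\dots,Y_B$ be independent random subsets of $\mathbb Z$, each containing every integer independently with probability $B^{-5}$. Put $Z^{(k)}=[N]\cap(Z_{j-1}\cup Y_1\cup\dots\cup Y_k)$. Define $\mc F^{(k)}(n)$ like $\mc F_j(n)$, with $Z^{(k)}$ in place of $Z_j$, and let $h^{(k)}(n)=\HH(f(n)\mid\mc F^{(k)}(n))$.

Fix $Z^{(k)}$, $D$, $n$ and $T$. Let $\iota_p=\II(f(n);f|_{n+DpT}\mid\mc F^{(k)}(n))$ if $n+DpT$ lies in the block of $n$, and let $\iota_p=0$ otherwise. Whenever $n+DpT\subset Y_{k+1}$ we have $h^{(k)}(n)-h^{(k+1)}(n)\ge\iota_p$. The sets $n+DpT$ with $p\in\mc P_j$ are disjoint, since these primes exceed $H$. So the events $n+DpT\subset Y_{k+1}$ are independent, and they have a common probability of at least $B^{-15}$. Since $|\mc P_j|\ge N^{1/2}$, one of them occurs with probability at least $1/2$. By symmetry, a prime chosen uniformly among those for which the event occurs is uniform in $\mc P_j$. Hence
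\[
\E_{p\in\mc P_j}\iota_p\le2\,\E_{Y_{k+1}}\big(h^{(k)}(n)-h^{(k+1)}(n)\big).
\]
Now take $Z_j=Z^{(k)}$ with $k$ uniform in $\{0,\dots,B-1\}$. The right side telescopes, so $\Gamma_j$ has expectation $O(H^3/B)$. The expectation of $|Z_j\setminus Z_{j-1}|$ is at most $N/B^4$. By Markov's inequality, some outcome meets both bounds up to a factor $3$. The lemma follows from~\eqref{eq:sizes}.
\end{proof}

Fix these sets. Let $U_j(D,p)$ be the largest number of pairwise disjoint progressions on which $f$ is unbalanced, each having difference $Dp$ and at most $H$ terms, and each lying in $L_D$ and in a single $j$-block. Define
\[
h_j(n)=\HH(f(n)\mid\mc F_j(n)),\qquad\eta_j=\Av h_j,\qquad\beta_j=\E_D\,\E_{p\in\mc P_j}\frac DN\,\E_{\ba}U_j(D,p).
\]
Since $\mc F_{j+1}(n)$ determines $\mc F_j(n)$, the sequence $\eta_j$ is non-increasing. Also $\eta_j\le1$.

\begin{lem}\label{lem:many}
We have $\eta_j\ll\Lambda^2\beta_j+H^{-1/2}$.
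\end{lem}

\begin{proof}
Fix $D$ and $p\in\mc P_j$. The intersection of $L_D$ with a $j$-block and a class modulo $p$ is a progression of difference $Dp$. Cut each of these into pieces of $H$ terms, allowing a shorter last piece. The number of pieces is $O(N/(DH)+N/B)=O(N/(DH))$. Apply Lemma~\ref{lem:unbalanced} to each piece, conditionally on each value of $\mc F_j$. Summing over the pieces and averaging gives
\[
\Av\,\E\Var(f(n)\mid\mc F_j(n))\ll W^2(\beta_j+1/H)+H^{11}\Gamma_j .
\]
Now use~\eqref{eq:entvar}, Lemma~\ref{lem:sample} and $W^2\le\Lambda$.
\end{proof}

The next lemma is the key step. Subadditivity of entropy alone would give the bound $\eta_j$.

\begin{lem}\label{lem:compress}
Let $j\in\mc J$. For each $D$, let $\mc I$ be a partition of $[N]$ into $O(N/2^j)$ intervals, each contained in a $j$-block. Then
\[
\E_D\,\frac DN\sum_{I\in\mc I}\HH\big(f|_{I\cap L_D}\ \big|\ \mc F_j(I)\big)\ll\Lambda^{-6}\eta_j+H^{-1/2}.
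\]
\end{lem}

\begin{proof}
Fix $D$ and $I$ with $\mc V:=I\cap L_D$ non-empty. Put $\theta=\Lambda^{-8}$ and $h(\mc V)=\sum_{n\in\mc V}h_j(n)$.

\textbf{Step 1: Revealing a few values.}
Let $n_1,n_2,\dots$ be independent uniform elements of $\mc V$. Let $\mc G_k$ consist of $\mc F_j(I)$ and the pairs $(n_i,f(n_i))$ with $i\le k$. For $n\in\mc V$,
\[
\frac1{|\mc V|}\sum_{n'\in\mc V}\II(f(n);f(n')\mid\mc G_k)=\HH(f(n)\mid\mc G_k)-\HH(f(n)\mid\mc G_{k+1}).
\]
Sum over $n\in\mc V$ and $0\le k\le\theta|\mc V|$. The right side telescopes, so for some such $k$ the variable $\mc G=\mc G_k$ satisfies
\begin{equation}\label{eq:pin}
\sum_{n,n'\in\mc V}\II(f(n);f(n')\mid\mc G)\le h(\mc V)/\theta .
\end{equation}
By the chain rule and subadditivity,
\begin{equation}\label{eq:chain}
\HH(f|_{\mc V}\mid\mc F_j(I))\le\theta h(\mc V)+\sum_{n\in\mc V\text{ poor}}h_j(n)+\sum_{n\in\mc V\text{ rich}}\HH(f(n)\mid\mc G).
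\end{equation}

\textbf{Step 2: The rich points.}
Let $m$ run over the products of at most $k_0$ distinct primes of $\mc Q$. There are at most $R^\lambda$ of these, and $\sum1/m\le e^\lambda$. Cut each progression $I\cap L_{Dm}$ into at most $|\mc V|/(mH)+2$ pieces of at most $H$ consecutive terms. The pieces do not depend on $\ba$, and $f$ is always balanced on them.

A rich point lies in at least $2^{k_0}\ge\Lambda^{16}$ pieces. Two distinct points $n,n'$ share at most one piece. Indeed, if they share a piece then $|n-n'|/D=im$ with $1\le i<H$, and this determines $m$, whose prime factors all exceed $H$. Apply Lemma~\ref{lem:balanced} to every piece, conditionally on each value of $\mc G$. By~\eqref{eq:pin},
\[
\Lambda^{16}\sum_{n\in\mc V\text{ rich}}\E\Var(f(n)\mid\mc G)\ll W^2\Big(\frac{e^\lambda|\mc V|}H+R^\lambda+\Lambda^8h(\mc V)\Big).
\]
Since $e^\lambda\ll\Lambda^{200}$, it follows from~\eqref{eq:entvar} that the last sum in~\eqref{eq:chain} is
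\[
\ll\Lambda^{-6}h(\mc V)+H^{-1/2}|\mc V|+R^\lambda .
\]

Finally, sum~\eqref{eq:chain} over $I$, multiply by $D/N$ and average over $D$. The terms $R^\lambda$ are negligible by~\eqref{eq:sizes}. The poor points are handled by Lemma~\ref{lem:poor}, which applies because $h_j$ does not depend on $D$.
\end{proof}

\begin{lem}\label{lem:decrement}
For each $j'\in\mc J$ we have
\[
\sum_{j\in\mc J,\ j\ge j'}\beta_j\ll\big(\Lambda^{-5}\eta_{j'}+\Lambda H^{-1/2}\big)\log N .
\]
\end{lem}

\begin{proof}
For a power of two $K\le H$, define $U_{j,K}$ and $\beta_{j,K}$ like $U_j$ and $\beta_j$, allowing only progressions whose number of terms lies in $(K/2,K]$. There are $O(\Lambda)$ values of $K$, and $\beta_j\le\sum_K\beta_{j,K}$.

Fix $K$ and $D$. Let $D'$ be the power of two in $[D,2D)$, and put $\ell_j=4KD'2^j$. Choose a shift $s$ uniformly modulo the largest $\ell_j$. A \emph{$j$-cell} is a non-empty intersection of a $j$-block with an interval $(s+k\ell_j,s+(k+1)\ell_j]$. There are $O(N/2^j)$ of them, with at most $B$ in each block, and every $(j+1)$-cell is a union of $j$-cells. For fixed $s$, put
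\[
E_j=\sum_{j\text{-cells }I}\HH\big(f|_{I\cap L_D}\mid\mc F_j(I)\big),
\]
and let $E_j=0$ for $j>\max\mc J$. Since $\mc F_{j+1}(I)$ determines both $\mc F_j(I)$ and $\ba_j$, subadditivity gives
\begin{equation}\label{eq:drop}
E_j-E_{j+1}\ge\sum_{j\text{-cells }I}\II\big(f|_{I\cap L_D};\ba_j\mid\mc F_j(I)\big).
\end{equation}

We bound the right side from below. The numbers $\sum_{p\in\mc P_j}\log p-\HH(\ba_j\mid\ba_{<j})$ are non-negative. By the chain rule their sum is at most $\sum_{p\in\mc P}\log p-\HH(\ba)\le N^{1-3\e}$. Therefore
\[
\HH(\ba_j\mid\mc F_j(I))\ge\sum_{p\in\mc P_j}\log p-N^{1-3\e}-|Z_j\cap I^*| .
\]
Let $b_p(I)$ be the number of classes modulo $p$ on whose intersection with $I\cap L_D$ the colouring is unbalanced. These classes are determined by $f|_{I\cap L_D}$, and $a_p$ is not one of them. So
\[
\HH\big(\ba_j\mid\mc F_j(I),f|_{I\cap L_D}\big)\le\sum_{p\in\mc P_j}\E_{\ba}\log(p-b_p(I))\le\sum_{p\in\mc P_j}\Big(\log p-\frac{\E_{\ba}b_p(I)}p\Big).
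\]
A progression counted by $U_{j,K}(D,p)$ has diameter at most $\ell_j/2$, so it lies in a single cell for at least half of the shifts. A class modulo $p$ meets $I\cap L_D$ in at most $9K$ points, which can hold at most $18$ disjoint such progressions. Thus $\E_s\sum_Ib_p(I)\ge U_{j,K}(D,p)/36$.

Insert these three bounds into~\eqref{eq:drop}. After multiplication by $D/N$, the error terms total $O(DN^{-\e}+DB^{-2})=O(1/B)$. Since $|\mc P_j|\gg2^j/\log N$, we obtain
\[
\frac{\beta_{j,K}}{\log N}\ll\E_D\,\E_s\,\frac DN(E_j-E_{j+1})+\frac1B .
\]
Sum over $j\ge j'$, bound the remaining term $E_{j'}$ by Lemma~\ref{lem:compress}, and then sum over $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
Split $\mc J$ into $5\Lambda+1$ consecutive ranges, each of length $\gg(\log N)/\Lambda$. By Lemma~\ref{lem:decrement}, the range beginning at $j'$ contains some $j$ with
\begin{equation}\label{eq:goodj}
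\beta_j\ll\Lambda^{-4}\eta_{j'}+\Lambda^2H^{-1/2}.
\end{equation}
For this $j$, Lemma~\ref{lem:many} gives $\eta_j\le\frac12\eta_{j'}+H^{-2/5}$. As $\eta_j$ is non-increasing, the last range begins at a point $j'$ with $\eta_{j'}\le2^{-5\Lambda}+2H^{-2/5}\le3H^{-2/5}$. Then~\eqref{eq:goodj} supplies $j$ with $\beta_j\le H^{-1/3}$. We take $P=2^j$.

Let $K\le2^\Lambda=H^{1/10}$, and divide the progressions in the proposition that meet $[N]$ into three types. Those which lie in one $j$-block and are balanced contribute at most $(1+o(1))W^2$. Those which lie in one $j$-block and are unbalanced number at most $2KU_j(D,p)$, because each of them meets fewer than $2K$ others. They contribute at most $2K^3\beta_j=o(1)$. The rest cross an endpoint of a block. There are $O(KN/B)$ of them, so they contribute $o(1)$ by~\eqref{eq:sizes}.
\end{proof}

\section{The Upper Bound}\label{sec:upper}

By monotonicity we may assume that $N$ is a power of $2$. Put
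\[
\kappa=(\log N)^{-1/10},\quad W=\lceil3\kappa\log N\rceil,\quad A=\exp((\log N)^{2/9}),\quad G=\lceil N^{\kappa^2/2}\rceil,
\]
and let $R$ be the power of $2$ in $[A^{\kappa/2},2A^{\kappa/2})$. Note that $R^{\kappa}$ exceeds every fixed power of $\log N$, and that $A^{\kappa/2}\ge e^{2/\kappa}$. For a function $g$ on $[N]$ and an interval $J$, write $g(J)=\sum_{n\in J}g(n)$.

Our starting colouring is $f_0(n)=f_3(x+n)$. Its sum over any $K$ consecutive elements of $L_d$ has absolute value at most
\begin{equation}\label{eq:bcc}
\log_3K+2 .
\end{equation}
To see this, factor out $f_3(d)$ and group the $K$ consecutive cofactors by their $3$-adic valuation $a$. Each $a$ with $3^a\le K$ contributes at most $1$, and at most one cofactor has a larger valuation.

\subsection{Private points}
For $s\le N$, call $n\in[N]$ \emph{$s$-private} if $x+n=sm$, where $m$ has no prime factor up to $N$. Such an $n$ determines $s$. For $d\le N$, it lies in $L_d$ exactly when $d\mid s$.

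\begin{lem}\label{lem:private}
For all $x$ outside a set of density at most $\exp(-\exp((\log N)^{3/4}))$, the following holds. For every $s\le N$, any $G$ consecutive elements of $L_s$ include an $s$-private point with $f_0=1$ and an $s$-private point with $f_0=-1$.
\end{lem}

\begin{proof}
Fix $s\le N$, $0\le i<N$ and $b\in\{1,2\}$. As $x$ varies, $m_0=\lfloor x/s\rfloor+i$ has independent uniform residues modulo the primes up to $N$. We seek $m\in(m_0,m_0+G]$ with $m\equiv b\pmod3$ and no prime factor up to $N$. This suffices, as $f_3(sm)=f_3(s)\chi_3(b)$.

By the fundamental lemma of the sieve~\cite[Chapter 6]{FI}, there is an absolute constant $u>1$ with the following property. Whatever $m_0$ is, there are $\gg G/\log G$ such $m\equiv b\pmod 3$ with no prime factor up to $z=G^{1/u}$. Each survives sieving by the primes in $(z,G]$ with probability $\gg1$. Changing the residue modulo one of these primes $p$ changes the number of survivors by at most $2G/p$, and $\sum_{p>z}(2G/p)^2\ll G^2/z$. By McDiarmid's inequality, $\gg G/\log G$ integers survive, except with probability $\exp(-\Omega(z/\log^2G))$.

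A prime $p>G$ reduces the number $S$ of survivors by one with probability $S/p$, and otherwise leaves it unchanged. For $0\le y\le1$, the new number $S'$ therefore satisfies $\E y^{S'}\le(y+(1-y)/p)^S$. Iterating this from $y=0$, the probability that the primes in $(G,N]$ remove all $S\gg G/\log G$ survivors is at most
\[
\Big(1-\prod_{G<p\le N}\Big(1-\frac1p\Big)\Big)^{S}\le\exp(-\Omega(G/\log N)).
\]
Since $\log z\asymp(\log N)^{4/5}$, a union bound over $s$, $i$ and $b$ completes the proof.
\end{proof}

Fix an $x$ with this property.

\subsection{Choosing the sites}
Let $\ell_s$ be the power of $2$ in $[N^\kappa s^{1+\kappa},2N^\kappa s^{1+\kappa})$, and let $M$ be the largest integer with $\ell_M\le N$. For $s\le M$, divide $[N]$ into \emph{$s$-cells} of length $\ell_s$, and divide each $s$-cell into $R$ equal intervals, called \emph{$s$-slots}. Every $dk$-cell is a union of $d$-cells, and
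\begin{equation}\label{eq:ratio}
\ell_d/\ell_{dk}\le2k^{-1-\kappa}.
\end{equation}

\begin{lem}\label{lem:sites}
In each $s$-slot, for every $s\le M$, one can choose two $s$-private points with opposite values of $f_0$, called \emph{$s$-sites}, so that the following holds. For every $d\le M$ and every $d$-cell $I$, the number $\nu_I(K)$ of $dk$-sites in $I$ with $k>K$ satisfies
\[
\nu_I(1)\ll R/\kappa,\qquad\nu_I(\sqrt R)\ll R^{1-\kappa/2}/\kappa,\qquad\nu_I(A)\le2W .
\]
\end{lem}

\begin{proof}
An $s$-slot contains $\lfloor\ell_s/(RsG)\rfloor\ge1$ disjoint intervals of length $sG$. Fix a suitable pair of points in each, by Lemma~\ref{lem:private}. Choose one of these pairs uniformly, independently for all slots. Then $\nu_I(K)\le2Y$, where $Y$ is a sum of independent indicator variables, one for each relevant slot.

Put $\Delta=(Nd)^\kappa$. For $s=dk$, at most $\ell_d/(sG)+2$ of the intervals meet $I$, and each is chosen with probability at most $2RsG/\ell_s$. So this $k$ contributes $O(Rk^{-1-\kappa}+RG\Delta^{-1}k^{-\kappa})$ to $\E Y$. It contributes nothing unless $I$ contains a $dk$-private point, which happens for at most $|I\cap L_d|\le3\Delta$ values of $k$. Hence, for $1\le K\le A$,
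\[
\E Y\ll\kappa^{-1}RK^{-\kappa}+RG\Delta^{-\kappa}\ll\kappa^{-1}RK^{-\kappa}.
\]
Now use the Chernoff bound $\PP(Y\ge t)\le(e\,\E Y/t)^t$. For $K=1$ and $K=\sqrt R$, take $t$ to be a large constant times $\kappa^{-1}RK^{-\kappa}$; this exceeds $3\log N$. For $K=A$ we have $e\,\E Y\le e^{-1/\kappa}$, and we take $t=W$. In each case the probability is at most $N^{-3}$. There are at most $N^2$ pairs $(d,I)$, so some choice works for all of them.
\end{proof}

\subsection{The corrections}
We construct functions $\psi_s$ and $u_s$ on $[N]$ for $s\le M$. The real-valued function $\psi_s$ is the ideal correction. Its rounding $u_s$ is supported on the $s$-sites and satisfies $u_s(n)\in\{0,-f_0(n)\}$. All functions with index greater than $M$ are zero. For $d\le M$, define
\begin{equation}\label{eq:defs}
g_d=\tfrac12f_01_{L_d}+\sum_{k\ge2}(u_{dk}-\psi_{dk}),\qquad\psi_d=-\sum_{k\ge1}\mu(k)\,\xi_{dk},
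\end{equation}
where $\mu$ is the M\"obius function and $\xi_d$ is obtained by averaging $g_d$ over each $d$-cell. Thus $g_d$ and $\psi_d$ are determined by the $u_{dk}$ with $k\ge2$.

\begin{prop}\label{prop:correct}
The functions $u_s$ can be chosen so that, for every $d\le M$,
\begin{enumerate}
\item[(a)] $|g_d(J)|\le4W$ for every interval $J$ contained in a $d$-cell;
\item[(b)] $(u_d-\psi_d)(J)\ll1$ for every interval $J$.
\end{enumerate}
\end{prop}

\begin{proof}[Deduction of Theorem~\ref{thm:upper} assuming Proposition~\ref{prop:correct}]
The $u_s$ have disjoint supports, so $f=f_0+2\sum_su_s$ takes the values $\pm1$. If $M<d\le N$, then $f=f_0$ on $L_d$ and $|L_d|\le3N^{2\kappa}$. By~\eqref{eq:bcc}, the sums along $L_d$ are then at most $W$.

Let $d\le M$. M\"obius inversion in~\eqref{eq:defs} gives $\sum_{k\ge1}\psi_{dk}=-\xi_d$. Hence
\[
\tfrac12f1_{L_d}=\tfrac12f_01_{L_d}+\sum_{k\ge1}u_{dk}=(g_d-\xi_d)+(u_d-\psi_d).
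\]
The function $g_d-\xi_d$ sums to zero over each $d$-cell. By (a), its sum over any subinterval of a $d$-cell is at most $8W$ in absolute value. Together with (b), this shows that $\mc D(x,N)\ll W\ll(\log N)^{9/10}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:correct}]
We work in stages, indexed by the powers of two $S$ in decreasing order. Stage $S$ chooses $u_s$ for all $s\le M$ in $(S/2,S]$. The functions $g_s$ and $\psi_s$ for these $s$ are already determined. Assume that (a) holds for all $d>S/2$. At the first stage this follows from~\eqref{eq:bcc}, since a $d$-cell contains at most $3N^{2\kappa}$ elements of $L_d$.

\textbf{Step 1: Rounding.}
By (a) and~\eqref{eq:ratio}, we have $|\psi_s|\le\sum_k4W/\ell_{sk}\ll W/(\kappa\ell_s)$. Also, $\psi_s$ is constant on $s$-cells. For an $s$-cell $(a,b]$, put
\[
m=\lfloor\psi_s([b])\rfloor-\lfloor\psi_s([a])\rfloor,
\]
so that $m\ll W/\kappa$. Let $\psi_s'$ equal $m/\ell_s$ on this cell. Then $|\psi_s'-\psi_s|\le1/\ell_s$, and $(\psi_s'-\psi_s)(J)\ll1$ for all intervals $J$.

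If $m\neq0$, divide the $R$ slots of the cell into $|m|$ \emph{groups}, where the $i$th group ends with slot number $\lfloor iR/|m|\rfloor$. In each group choose one slot, and put $u_s=\sgn m$ at the site of that slot where $f_0=-\sgn m$. Elsewhere put $u_s=0$.

Let $y_s$ be the expectation of $u_s$ when the slots are chosen uniformly and independently, and put $\tau=W/(\kappa R)$. Each group has $\gg1/\tau$ slots, so $|y_s|\ll\tau$. At the ends of the groups, the partial sums of $y_s$ and $\psi_s'$ differ by at most $|m|/R$. Within a group, both change linearly from the end of one slot to the next. Therefore
\begin{equation}\label{eq:bias}
(y_s-\psi_s')(J)\ll\tau\qquad\text{for all intervals }J.
\end{equation}
Whichever slots are chosen, $u_s-y_s$ sums to zero over each group, and so $|(u_s-y_s)(J)|\le2$. This proves (b) for the present stage.

\textbf{Step 2: Choosing the slots.}
We claim that the slots can be chosen so that
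\begin{equation}\label{eq:lll}
\Big|\sum_{S/2<s\le S,\ d\mid s}(u_s-y_s)(J)\Big|\le C\kappa^{-1}\sqrt{W\log A}
\end{equation}
whenever $S/(2A)\le d\le S/2$ and $J$ is a subinterval of a $d$-cell $I$. Here $C$ is an absolute constant.

Under the random choice, the sum in~\eqref{eq:lll} is a sum of independent centred variables bounded by $1$, one for each group with a site in $I$. Their total variance is $\ll\tau\nu_I(1)\ll W\kappa^{-2}$. Since $\log A=o(W)$, Bernstein's inequality bounds the probability of failure by $A^{-10}$, provided $C$ is large. As $\nu_I(1)<A$, at most $A^2$ intervals $J$ need to be considered. So the event that~\eqref{eq:lll} fails for a given pair $(d,I)$ has probability at most $A^{-8}$.

This event depends on at most $A$ groups. Each group has at most $2R\le A$ sites. Each $s$-site is relevant to at most $2A$ pairs $(d,I)$, because $s/d\le2A$. Thus each event shares a group with at most $2A^3$ others, and the local lemma proves the claim.

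\textbf{Step 3: Closing the induction.}
Let $S/4<d\le S/2$, and let $J$ be a subinterval of a $d$-cell $I$. All the $u_{dk}$ with $k\ge2$ have now been chosen. The first term of $g_d$ contributes at most $W/2$ to $|g_d(J)|$, by~\eqref{eq:bcc}. We split the other terms as
\[
u_{dk}-\psi_{dk}=(\psi'_{dk}-\psi_{dk})+(y_{dk}-\psi'_{dk})+(u_{dk}-y_{dk}).
\]
By~\eqref{eq:ratio}, the first differences contribute $O(1/\kappa)=o(W)$ in total.

For the second differences, we use~\eqref{eq:bias} when $k\le\sqrt R$. When $k>\sqrt R$ we bound $y_{dk}$ and $\psi'_{dk}$ separately. By Lemma~\ref{lem:sites}, the total is
\[
\ll\tau\sqrt R+\tau\nu_I(\sqrt R)+\frac W\kappa\sum_{k>\sqrt R}k^{-1-\kappa}\ll W\kappa^{-2}R^{-\kappa/2}=o(W).
\]

We group the third differences according to the stage $S'\ge2d$ to which $dk$ belongs. By~\eqref{eq:lll}, the $O(\log A)$ stages with $S'\le2Ad$ contribute
\[
\ll\kappa^{-1}W^{1/2}(\log A)^{3/2}\ll(\log N)^{53/60}=o(W).
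\]
In all other stages $k>A$, and these contribute at most $\nu_I(A)\le2W$.

Altogether $|g_d(J)|\le(5/2+o(1))W$. The implied constants depend only on the constant $4$ in (a), and not on the stage. So (a) holds for $d$, and the induction is complete.
\end{proof}

\end{document}
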